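\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bg}{\mathbf g}
\newcommand{\bv}{\mathbf v}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Mattila's intersection conjecture holds in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

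\begin{document}

\begin{abstract}
Let $A,B\subset\R^2$ be Borel sets with $\mathcal H^s(A)>0$, $\mathcal H^t(B)>0$ and $s+t>2$. We prove that for almost every $g\in O(2)$ the set $A\cap(gB+z)$ has Hausdorff dimension at least $s+t-2$ for a positive measure set of translations $z$. In particular $A-gB$ has positive area. This settles the planar case of a conjecture of Mattila. For sets of equal dimension, it lowers the threshold for positive area from $(\sqrt{13}-1)/2$ to the sharp value $1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A,B\subset\R^n$, $n\ge2$, be Borel sets with $\dim A+\dim B>n$, where $\dim$ is Hausdorff dimension. Mattila \cite[(1.8)]{Msurvey} conjectured that for almost every $g\in O(n)$ and every $\varepsilon>0$,
\begin{equation}\label{conj}
\mathcal L^n\{z:\dim (A\cap(gB+z))\ge\dim A+\dim B-n-\varepsilon\}>0 .
\end{equation}
The problem goes back to Mattila \cite{M84} and Kahane \cite{K}, who proved the analogue in which dilations are also allowed. Even the weaker assertion $\mathcal L^n(A-gB)>0$, which only says that the intersections are nonempty, has been open. The best previous results in the plane are the following.
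\begin{itemize}
\item Mattila \cite{M85} proved \eqref{conj} when one of the sets has dimension greater than $3/2$.
\item Mattila proved \eqref{conj} when $\dim A+\frac12\dim B>2$, hence when both dimensions exceed $4/3$; see \cite{M21,M22} and \cite[Section 6]{Msurvey}.
\item Pham, Shen and Tran \cite{PST} recently deduced from the Kakeya theorem of Wang and Zahl that $\dim(A-gB)\ge\min\{2,\dim A+\dim B\}$ for almost every $g$. By a different method they proved $\mathcal L^2(A-gB)>0$ for almost every $g$ when both dimensions exceed $(\sqrt{13}-1)/2=1.3027\ldots$, and in a related asymmetric range.
\end{itemize}
We obtain the full range.

\begin{theorem}\label{sets}
Let $A,B\subset\R^2$ be Borel sets.
\begin{enumerate}
\item[(a)] Suppose $\mathcal H^s(A)>0$, $\mathcal H^t(B)>0$ and $s+t>2$. Then for almost every $g\in O(2)$,
\[
\dim(A\cap(gB+z))\ge s+t-2
\]
for all $z$ in a set of positive Lebesgue measure. In particular \eqref{conj} holds for $n=2$.
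\item[(b)] If $\dim A+\dim B>2$, then $\mathcal L^2(A-gB)>0$ for all $g$ outside a subset of $O(2)$ of Hausdorff dimension strictly less than $1$.
\end{enumerate}
\end{theorem}

The strict inequality is necessary: if $A$ is a segment and $B$ is the four-corner Cantor set, then $A-gB$ is null for almost every $g$. The value $s+t-2$ is also sharp, since almost every intersection has dimension at most $\dim(A\times B)-2$ \cite[(1.4)]{Msurvey}. We do not address $n\ge3$.

Identify $\R^2$ with $\C$, and put
\[
S_\theta(x,y)=x-e^{i\theta}y,\qquad c_s(\mu)=\sup_{x,\,r>0}r^{-s}\mu(B(x,r)).
\]

\begin{theorem}\label{measures}
Let $s,t\in(0,2]$ and $s+t>2$. There is $\varepsilon=\varepsilon(s,t)>0$ with the following property. Let $\mu,\nu$ be probability measures on the unit disc with $c_s(\mu),c_t(\nu)<\infty$. Then $S_{\theta\#}(\mu\times\nu)$ has a density $\rho_\theta$ for almost every $\theta$, and
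\[
\int_0^{2\pi}\|\rho_\theta(\cdot+z)-\rho_\theta\|_{L^1}\,d\theta\lesssim_{s,t} c_s(\mu)c_t(\nu)|z|^\varepsilon,
\qquad
\int_0^{2\pi}\|\rho_\theta\|_{L^{1+\varepsilon}}^{1+\varepsilon}\,d\theta<\infty .
\]
\end{theorem}

\subsection*{The method}
Our starting point is Harris's paper \cite{H} on the $SL_2$ Kakeya problem. There, point-line duality identifies a restricted family of projections with a Kakeya problem in $\R^3$. The $L^2$ estimate fails, but an $L^p$ estimate with $p<2$ is proved by bootstrapping an exponent, because the ``bad'' part of a measure is another instance of the same problem. The $L^p$ estimate then gives an intersection theorem.

We apply this scheme to $S_\theta$, running the duality in the opposite direction. A pair $(x,y)$ corresponds to the curve $\theta\mapsto(\theta,S_\theta(x,y))$, which is a line in the coordinates of Elekes--Sharir and Guth--Katz \cite{GK}. The Kakeya theorem applies to these lines, as in \cite{PST}, but it loses a factor $\delta^{-\varepsilon}$ at scale $\delta$. Positive measure requires a gain.

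Suppose there is no gain at frequency $1/\delta$. We show in Section~\ref{sec:planes} that the lines through a typical point are then nearly coplanar, or ``plany'' in the language of \cite{KLT}. In Section~\ref{sec:rigid} we show that this forces $\mu$ to concentrate near a line. When $\mu$ is carried by a line, the dual lines are, up to an affine map, precisely $SL_2$ lines as in \cite{H}. The concentrated part is a new counterexample, living in a thinner strip. In Section~\ref{sec:boot} we bootstrap the width of the strip down to $\delta^{1/2}$, where cone decoupling gives a contradiction.

\subsection*{Results used}
Apart from textbook facts we use three theorems. An $r$-tube is the $r$-neighbourhood of a unit segment.

\begin{known}[Wang--Zahl \cite{WZ}, in the form of {\cite[Theorem 1.1]{GWZ}}]\label{WZ}
For every $\varepsilon>0$ there is $\varepsilon'>0$ such that the following holds for small $r$. Let $\mathbb T$ be a set of $r$-tubes in the unit ball of $\R^3$ with $\sum_{T\subset K}|T|\le r^{-\varepsilon'}|K|$ for all convex $K$. If $Y(T)\subset T$ and $|Y(T)|\ge r^{\varepsilon'}|T|$ for all $T$, then $|\bigcup_T Y(T)|\ge r^\varepsilon\sum_T|T|$.
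\end{known}

\begin{known}[Bourgain \cite{B}; see {\cite[Theorem 1.5]{OSS}} with all $s_j=\eta/2$]\label{mult}
For every $\eta\in(0,1]$ there are $k\in\mathbb N$ and $c>0$ such that the following holds for real $N$ with $|N|$ large. If $\pi$ is a probability measure on $[-1,1]$ with $\pi(B(d,\varrho))\le|N|^c\varrho^\eta$ for all $d$ and all $\varrho\ge1/|N|$, then
\[
\Big|\int e^{iNd_1\cdots d_k}\,d\pi(d_1)\cdots d\pi(d_k)\Big|\le|N|^{-c}.
\]
\end{known}

\begin{known}[Bourgain--Demeter {\cite[Theorem 1.2]{BD}}]\label{dec}
Let the functions $F_J$ on $\R^3$ have Fourier supports in the $O(\alpha^2)$-neighbourhood of the cone $\{(|\zeta|,\zeta):\frac14\le|\zeta|\le4\}$, over boundedly overlapping sectors of angle $O(\alpha)$. Then $\|\sum_JF_J\|_6\lesssim_\varepsilon\alpha^{-\varepsilon}(\sum_J\|F_J\|_6^2)^{1/2}$.
\end{known}

\section{Conventions and entropy}

Fix $s,t$ as in Theorem~\ref{measures}. Since $S_\theta(x,y)=-e^{i\theta}S_{-\theta}(y,x)$, we may assume $t\ge s$. Thus
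\[
t>1,\qquad \eta:=(s+t-2)/2\in(0,1].
\]

We argue along sequences $\delta\to0$ and pass to subsequences freely. Measures, functions and events may depend on $\delta$, but exponents such as $a,b,c,\kappa$ do not. We write $F\la F'$ if $F\le\delta^{-o(1)}F'$, uniformly in all other parameters. ``Bounded'' means bounded uniformly in $\delta$. A nonnegative quantity that is not $\ga1$ is at most $\delta^c$ along a subsequence, for some $c>0$.

Until Section~\ref{sec:final}, $\mu,\nu$ are probability measures on $B(0,2)$ with $c_s(\mu),c_t(\nu)\la1$. The triple $(x,y,\theta)$ has law $\PP=\mu\times\nu\times\mathcal L^1|_{[0,1]}$. An event $E$ is \emph{large} if $\PP(E)\ga1$. To \emph{refine} $E$ is to replace it by a large subevent.

A \emph{variable} is a Borel function of $(x,y,\theta)$ with $\delta^{-O(1)}$ values. If $Z$ is a bounded $\R^d$-valued function and $b\ge0$, let $[Z]_b$ be the dyadic cube with side in $[\delta^b,2\delta^b)$ that contains $Z$. We always write
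\[
\ell=(x,y),\qquad z=x-e^{i\theta}y,\qquad \bg=(\theta,z),\qquad G=[\bg]_2 .
\]

Let $E$ be large and let $V$ be a variable. Discard the values of $V$ with probability below a high power of $\delta$, pigeonhole dyadically, and pass to a subsequence. This refines $E$ so that, for some number $h(V)\ge0$,
\begin{equation}\label{unif}
\text{every value taken by $V$ on $E$ has $\PP$-probability }\delta^{h(V)+o(1)}.
\end{equation}
A diagonal argument achieves this for countably many variables at once. For tuples containing discretisations $[Z]_b$ it is enough to treat rational $b$. Indeed $h$ is monotone and Lipschitz in $b$, so \eqref{unif} follows for real $b$, locally uniformly. \emph{We always assume that the current event $E$ has been refined so that \eqref{unif} holds for all tuples of variables under discussion.} Later refinements do not change $h$.

Put $h(V|W)=h(V,W)-h(W)$ and $I(V;V'|W)=h(V|W)-h(V|V',W)$. Call a value of $W$ \emph{popular} if $E$ has conditional probability at least $\PP(E)/2$ given that value. Popular values account for at least half of $E$. The following rules are immediate from \eqref{unif}.

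\begin{enumerate}
\item[(E1)] Under $\PP(\cdot|E)$, the variable $V$ has $\la\delta^{-h(V)}$ values, each of probability $\la\delta^{h(V)}$. So its Shannon entropy is $(h(V)+o(1))\log(1/\delta)$, and $h$ satisfies the Shannon inequalities.
\item[(E2)] If $V,V'$ are conditionally independent given $W$ under $\PP$, then $I(V;V'|W)=0$.
\item[(E3)] On $E$, every value of $W$ occurs with $\la\delta^{-h(V|W)}$ values of $V$. Every popular value occurs with $\ga\delta^{-h(V|W)}$ values of $V$.
\end{enumerate}

We say that $W$ \emph{determines} $V$ if $h(V|W)=0$. By (E3), $W$ determines $[Z]_b$ if on $E$ it fixes $Z$ up to an error $\la\delta^b$. Conversely, if $W$ determines $V$, we can refine $E$ so that $V$ is a function of $W$ on $E$.

\begin{lemma}[Two lines determine a point]\label{two}
Let $A$ be a bounded $\R^2$-valued function and let $W,D$ be variables. Suppose that on $E$ the point $A$ is at distance $\la\delta^b$ from a line which is a function of $(W,D)$. Let $\phi$ be the angle of this line. If $h([\phi]_c|W,[A]_b)>0$ for all small $c>0$, then
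\[
h([A]_b|W)\le2I([A]_b;D|W).
\]
\end{lemma}

\begin{proof}
Work with Shannon entropy $\mathrm H$ and mutual information $\mathrm I$ under $\PP(\cdot|E)$. Let $D'$ be a conditionally independent copy of $D$ given $(W,[A]_b)$, and fix a small $c>0$. With probability $1-o(1)$, the value of $(W,[A]_b)$ is one given which $E$ has $\PP$-probability at least $\PP(E)/\log(1/\delta)$. Given such a value, each value of $[\phi]_c$ has probability $o(1)$. So with probability $1-o(1)$ the lines attached to $D,D'$ make an angle at least $\delta^c$. They then leave $\la\delta^{-c}$ possibilities for $[A]_b$. Hence
\[
\mathrm H([A]_b|W)\le \mathrm I([A]_b;D,D'|W)+(c+o(1))\log(1/\delta).
\]
Conditional independence gives $\mathrm I([A]_b;D,D'|W)\le2\,\mathrm I([A]_b;D|W)$. Now use (E1) and let $c\to0$.
\end{proof}

\section{Consequences of the Kakeya theorem}

The first lemma is a variant of the argument in \cite[Section 2]{PST}. For $F\subset[0,1]\times\C$, let $F^r$ be obtained by replacing each $\theta$-slice of $F$ by its $r$-neighbourhood.

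\begin{lemma}\label{kak}
Let $r=\delta^b$ with $b>0$, and let $\eta'\ge0$ and $M\ge1$. Let $\mu',\nu'$ be measures on a bounded subset of $\C$ with
\[
\mu'(B(x,\varrho))\,\nu'(B(y,\varrho))\la M\varrho^{2+\eta'}\qquad(x,y\in\C,\ r\le\varrho\le1).
\]
Let $m\le\mu'\times\nu'$ have mass at most $1$. If $(m\times\mathcal L^1)\{(\theta,S_\theta(x,y))\in F\}\ga1$, then $|F^r|\ga M^{-2/(2+\eta')}$.
\end{lemma}

\begin{proof}
Use the coordinates $\tau=\tan(\theta/2)$ and $e^{-i\theta/2}z/\cos(\theta/2)$. The curve of $(x,y)$ becomes part of the segment
\[
\{(\tau,\ x-y-i\tau(x+y)):0\le\tau\le1\}.
\]
Let $K$ be a box with sides $r\le r_1\le r_2\le r_3\sim1$, and let $K^*$ be the set of pairs whose segment lies in $K$.

The segments have bounded slope. So if $r_2$ is small and $K^*\neq\emptyset$, the $\tau$-slices of $K$ have diameter $O(r_2)$. Taking $\tau=0,1$ shows that $K^*$ has diameter $O(r_2)$. Similarly, if $r_1$ is small, the $\C$-component $n$ of the unit vector along the shortest side has $|n|\sim1$. The difference $(x',y')$ of two elements of $K^*$ satisfies
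\[
|n\cdot(x'-y')|+|n\cdot i(x'+y')|\lesssim r_1 .
\]
So the sections of $K^*$ with $x$ fixed, or with $y$ fixed, have diameter $O(r_1)$. These diameter bounds are trivial when the corresponding $r_j$ is not small.

Let $M_\mu(\varrho)=\sup_x\mu'(B(x,\varrho))$, and define $M_\nu$ likewise. Bounding a minimum by a geometric mean,
\[
m(K^*)\lesssim\min\{M_\mu(r_1)M_\nu(r_2),M_\mu(r_2)M_\nu(r_1)\}\la M|K|^{1+\eta'/2}.
\]
Since also $m(K^*)\le1$, we get $m(K^*)\la M'|K|$, where $M'=M^{2/(2+\eta')}$.

The pairs whose curves spend time $\ga1$ in $F$ have mass $\ga1$. Restrict $m$ to them and normalise. One such curve gives $|F^r|\ga r^2$, so we may assume $M'\le r^{-2}$. Sample $\lceil r^{-2}/M'\rceil$ pairs independently. By John's theorem and a net argument, there are $r^{-O(1)}$ boxes such that every convex subset of a fixed ball that contains an $r$-tube lies in one of comparable volume. For each such box $K$, the expected number of sampled segments in $K$ is $\la r^{-2}|K|$, and $r^{-2}|K|\gtrsim1$. By Chernoff's inequality and a union bound, some sample has $\la r^{-2}|K|$ segments in every $K$. In particular each segment is repeated $\la1$ times.

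Shrink by a constant factor, extend the segments to unit length, and shade their $r$-tubes by the image of $F^r$. Theorem~\ref{WZ} gives $|F^r|\ga r^2\cdot r^{-2}/M'$.
\end{proof}

\begin{lemma}\label{kakent}
Let $C$ be a variable depending only on $x$, and $D$ a variable depending only on $\ell$. Let $b\in[0,1]$ and $\eta'\ge0$. Suppose $h([\ell]_{b'}|C,[\ell]_b)\ge(2+\eta')(b'-b)$ for all $b'\ge b$. Then
\[
h(G|C,[\ell]_b,D)\ge6-2b-\frac2{2+\eta'}\,h(D|C,[\ell]_b).
\]
\end{lemma}

\begin{proof}
Fix a popular value of $(C,[\ell]_b,D)$, and let $(x^0,y^0)$ be a corner of the cube $[\ell]_b$. Given the value of $(C,[\ell]_b)$, the law of $\ell$ is a product. Restrict its first factor to those $x$ for which the variables $(C,[x]_{b'})$, $b\le b'\le2$, obey the estimates \eqref{unif}. Restrict the second factor likewise, using $[y]_{b'}$. This loses no point of $E$. Translate by $-(x^0,y^0)$ and dilate by $\delta^{-b}$. The two factors now satisfy the ball condition of Lemma~\ref{kak} with $r=\delta^{2-b}$ and $M=1$.

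Conditioning also on the value of $D$ gives a measure $m$ to which Lemma~\ref{kak} applies with $M=\delta^{-h(D|C,[\ell]_b)}$. Let $F$ be the union of the cubes $G$ occurring on $E$ with our fixed value, written in the coordinates $(\theta,\delta^{-b}(z-S_\theta(x^0,y^0)))$. Popularity gives the hypothesis on $F$. By (E3), $|F^r|\la\delta^{6-2b-h(G|C,[\ell]_b,D)}$, and the claim follows.
\end{proof}

The function $\Phi(b)=h([\ell]_b)-(2+\eta)b$ is continuous and $\Phi(0)=0$. The Frostman bounds give $\Phi(b)\ge\eta b$. Call $a\in[0,1)$ \emph{good} if $\Phi(b)>\Phi(a)$ for all $b>a$. Then $0$ is good. Moreover \emph{every good $a$ is a limit of larger good numbers}: take the largest $b$ with $\Phi(b)\le\Phi(a)+\varepsilon$, and let $\varepsilon\downarrow0$.

\begin{corollary}\label{cor}
Let $a$ be good.
\begin{enumerate}
\item[(i)] $h(G|[\ell]_a)=6-2a$. In particular $h(G)=6$.
\item[(ii)] If $D$ depends only on $\ell$, then $h(D|G,[\ell]_a)\ge\frac{\eta}{2+\eta}h(D|[\ell]_a)$.
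\item[(iii)] If $V$ is determined by $G$, and also by a variable depending only on $\ell$, then $V$ is constant on a large subevent.
\item[(iv)] If $C$ depends only on $x$ and $h(C)\le\eta$, then $I(C;G|[\bg]_{1/2})=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The upper bound in (i) is a count of cubes. The lower bound is Lemma~\ref{kakent} with $C,D$ trivial. With general $D$, that lemma gives $I(D;G|[\ell]_a)\le\frac2{2+\eta}h(D|[\ell]_a)$, which is (ii). For (iii), refine so that $V$ agrees on $E$ with a function of $\ell$. Then (ii) with $a=0$ gives $h(V)=0$.

For (iv), the function $h([\ell]_b|C)-2b$ vanishes at $0$ and is at least $2\eta b-\eta$. So it attains its minimum at some $b\le1/2$. Lemma~\ref{kakent} with $\eta'=0$ gives $h(G|C,[\ell]_b)\ge6-2b$. Since $([\ell]_b,[\theta]_b)$ determines $[\bg]_b$, we get $h(G|C,[\bg]_b)\ge6-3b$. Therefore $h(G|C,[\bg]_{1/2})\ge9/2\ge h(G|[\bg]_{1/2})$.
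\end{proof}

\section{High frequencies force planes}\label{sec:planes}

Put
\[
\cX f(x,y)=\int f(\theta,S_\theta(x,y))\,d\theta,\qquad
\Xi_\alpha=\{\xi:\tfrac12\le\delta|\xi|\le2,\ |\arg\xi|\le\alpha\}.
\]

\begin{definition}
A \emph{bad configuration of exponent $\lambda\in[0,1/2]$} is a sequence $(\delta,\alpha,\mu,\nu,f)$ with $\delta\to0$ such that:
\begin{itemize}
\item $\alpha=\delta^{\lambda+o(1)}$ and $\alpha\le1/10$;
\item $\mu$ and $\nu$ are probability measures on $[-1,1]\times[-\alpha,\alpha]$ and on the unit disc respectively, with $c_s(\mu),c_t(\nu)\la1$;
\item $f$ is a Borel function on $\R\times\C$ with $|f|\le1$, vanishing for $\theta\notin[0,1]$, and each $f(\theta,\cdot)$ is continuous with Fourier support in $\Xi_\alpha$;
\item $\EE|\cX f(\ell)|\ga1$.
\end{itemize}
\end{definition}

Our aim is to show that none exists. In a bad configuration we write $x=x_1+i\alpha u$, so that $|x_1|,|u|\le1$.

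\begin{lemma}\label{planes}
Take a bad configuration with $\lambda<1/2$, and let $\kappa=\min\{\eta,1-2\lambda\}/10$. Suppose all $f(\theta,\cdot)$ have Fourier support in $\Xi\subset\Xi_\alpha$. Then there are bounded real functions $p,q$ of $G$, and a large event on which
\[
|\cX f(\ell)|\ga1,\qquad|u-p-qx_1|\le\delta^\kappa,\qquad
\operatorname{dist}\Big(q,\Big\{\frac{\xi_2}{\alpha\xi_1}:\xi\in\Xi\Big\}\Big)\le\delta^\kappa .
\]
\end{lemma}

\begin{proof}
Put $K=\delta^{-3\kappa}$ and $R=K\delta/\alpha$. Then $R^2/\delta\le\delta^{\kappa}$ for small $\delta$. Fix a smooth probability density $\varphi$ supported in $[-1,1]$, and let
\[
J(\ell,\theta)=\int f(\theta+R\tau,S_{\theta+R\tau}(\ell))\,\varphi(\tau)\,d\tau .
\]
Since $\int_\R J\,d\theta=\cX f$, we have $\int_0^1|J|\,d\theta\ge|\cX f|-2R$. So there is a large event $E$ on which $|\cX f|\ga1$ and $|J|\ga1$.

\emph{Local coordinates.} Let $Q$ be the dyadic cube of side $\sim R$ containing $G$, with corner $(\theta^0,z^0)$. Define the affine map
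\[
\Lambda_Q(\theta,z)=\Big(\frac{\theta-\theta^0}R,\ \frac{\Re z^\flat}{K\delta},\ \frac{\Im z^\flat}R\Big),\qquad z^\flat=z-z^0-iz^0(\theta-\theta^0).
\]
Its Jacobian is $N=(R^2K\delta)^{-1}$, and $\Lambda_Q(G)$ has diameter $O(\delta)$. Let $\Pi$ record $Q$ and the unit lattice cube containing the image of the centre of $G$. Then $\Pi$ is a function of $G$, has $O(N)$ values, and determines $[\bg]_{1/2}$.

Let $f_\Pi=\chi_\Pi\cdot(f\circ\Lambda_Q^{-1})$, where $\chi_\Pi$ is a translate of a fixed smooth bump and equals $1$ within distance $10$ of the lattice cube. Then $\|f_\Pi\|_2\lesssim1$. In its last two variables, $f\circ\Lambda_Q^{-1}$ has Fourier support in
\[
\widetilde\Xi=\{K(\delta\xi_1,\delta\xi_2/\alpha):\xi\in\Xi\}.
\]
Hence $f_\Pi$ is $O(K)$-Lipschitz in those variables.

For $|\tau|\le1$ we have $S_{\theta+R\tau}(\ell)=z+iR\tau(z^0-x)+O(R^2)$. The error changes $f$ by $O(R^2/\delta)$. Apart from this error, the curve is $\Lambda_Q(\bg)+\tau(1,u,-x_1)$ in the new coordinates. Let $C=[(x_1,u)]_{4\kappa}$, and let $\bv$ be the value of $(1,u,-x_1)$ at a corner of $C$. Replacing the direction by $\bv$ changes $f_\Pi$ by $O(K\delta^{4\kappa})=O(\delta^\kappa)$. So on $E$ the function
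\[
f_{\Pi,C}=\int f_\Pi(\cdot+\tau\bv)\varphi(\tau)\,d\tau
\]
has modulus $\ga1$ at $\Lambda_Q(\bg)$. Its derivative along $\bv$ is $O(1)$, so it is $O(K)$-Lipschitz in all three variables. Therefore $|f_{\Pi,C}|\ga1$ on all of $\Lambda_Q(G)$.

\emph{The cubes fill the box.} Since $h(C)\le8\kappa\le\eta$, Corollary~\ref{cor}(iv) gives $I(C;G|\Pi)=0$. Thus $h(G|\Pi,C)=6-h(\Pi)$. By (E3), each popular value of $(\Pi,C)$ occurs with $\ga\delta^{-6}/N$ cubes $G$. Their images under $\Lambda_Q$ have total volume $\ga1$. For such a value, Plancherel's theorem gives
\[
\int_{\R^3}|\widehat{f_\Pi}(\zeta)|^2|\widehat\varphi(\bv\cdot\zeta)|^2\,d\zeta\ga1 .
\]
Let $\sigma_\Pi$ be the measure $|\widehat{f_\Pi}|^2d\zeta$ restricted to the $\delta^{-\kappa}$-neighbourhood of $\R\times\widetilde\Xi$. It has mass $O(1)$. By the smoothness of $\chi_\Pi$ and $\varphi$, the complement of this neighbourhood and the region $|\bv\cdot\zeta|>\delta^{-\kappa}$ contribute $O(\delta)$ to the integral. So
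\[
\sigma_\Pi\{\zeta:|\bv\cdot\zeta|\le\delta^{-\kappa}\}\ga1 .
\]
By Fubini's theorem we can choose, for each value of $\Pi$, a point $\zeta=(\zeta_0,\zeta_1,\zeta_2)$ of that neighbourhood so that $|\bv\cdot\zeta|\le\delta^{-\kappa}$ on a large subevent of $E$.

Here $\zeta_1\sim K$ and $|\zeta_2|\lesssim K$. Put $q=\zeta_2/\zeta_1$ and $p=-\zeta_0/\zeta_1$. On the subevent, both required inequalities hold with $O(\delta^{2\kappa})$ on the right. In particular $p$ is bounded there. We set $p=0$ for values of $\Pi$ that do not occur on it.
\end{proof}

\section{A sum-product lemma}

\begin{lemma}\label{sp}
Let $r=\delta^v$ with $v>0$. Let $\pi$ be a measure on a finite subset of $[0,1]$. Let $\sigma$ and $m_\tau$, $\tau\in\operatorname{spt}\pi$, be measures on a bounded subset of $\R^2$. Suppose that all have mass at most $1$, and that:
\begin{enumerate}
\item[(a)] $\pi(B(\tau,\varrho))\la\varrho^\eta$ for $\varrho\ge r$;
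\item[(b)] $\sigma$ and all $m_\tau$ give mass $\la r$ to every $r$-ball;
\item[(c)] there are sets $W(\Psi)$, each a union of $\la1/r$ squares of the $r$-grid, such that $A+\tau\Psi\in W(\Psi)$ on a set of $dm_\tau(A)\,d\pi(\tau)\,d\sigma(\Psi)$-measure $\ga1$.
\end{enumerate}
Then some $m_\tau$ gives mass $\ga1$ to the $r^{1/3}$-neighbourhood of a line.
\end{lemma}

\begin{proof}
By (c) and Cauchy--Schwarz, the set of $(\tau,A,\tau',A',\Psi)$ with $|A-A'+(\tau-\tau')\Psi|\le2r$ has measure $\ga r$. Majorise the indicator of $B(0,2r)$ by a nonnegative bump with Fourier support in $B(0,1/r)$. This gives
\begin{equation}\label{triple}
\iint\!\int_{|\zeta|\le1/r}|\widehat m_\tau(\zeta)|\,|\widehat m_{\tau'}(\zeta)|\,|\widehat\sigma((\tau-\tau')\zeta)|\,d\zeta\,d\pi(\tau)\,d\pi(\tau')\ga1/r .
\end{equation}
By (b), the integrals of $|\widehat m_\tau|^2$ and $|\widehat\sigma|^2$ over $B(0,1/r)$ are $\la1/r$. So by (a) we can choose $\epsilon_1\ga1$ such that the pairs with $|\tau-\tau'|<\epsilon_1$ contribute at most a quarter of \eqref{triple}. For the other pairs, the region where one of the three factors is below $\epsilon_2$ contributes $\la\epsilon_2/(\epsilon_1r)$, by Cauchy--Schwarz applied to the remaining two factors. Choose $\epsilon_2\ga1$ so that this is at most another quarter.

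Hence there is $\tau'$ with the following property. Put $m=m_{\tau'}$, and let $Z_1,Z_2\subset B(0,1/r)$ be the sets where $|\widehat m|\ge\epsilon_2$ and $|\widehat\sigma|\ge\epsilon_2$ respectively. Let $\pi'$ be the image of $\pi$ under $\tau\mapsto d=\tau-\tau'$, restricted to $|d|\ge\epsilon_1$. Then
\[
|Z_1|,|Z_2|\la1/r,\qquad\int|Z_1\cap d^{-1}Z_2|\,d\pi'(d)\ga1/r .
\]
In particular $\pi'$ has mass $\ga1$. Normalise it to be a probability measure; it still satisfies (a).

The dilations $U_dF(\zeta)=|d|F(d\,\zeta)$ are unitary on $L^2(\R^2)$. For $U=\int U_d\,d\pi'(d)$ we have $\langle U1_{Z_2},1_{Z_1}\rangle\ga1/r$, and so $\langle UU^*1_{Z_1},1_{Z_1}\rangle\ga1/r$. Take $k$ from Theorem~\ref{mult}. Jensen's inequality for the spectral measure of $UU^*$ gives $\langle(UU^*)^k1_{Z_1},1_{Z_1}\rangle\ga1/r$. Thus
\[
\int_{Z_1}(\pi')^{2k}\Big\{\frac{d_1\cdots d_k}{d_1'\cdots d_k'}\,\zeta\in Z_1\Big\}\,d\zeta\ga1/r .
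\]
The disc $|\zeta|<r^{-0.45}$ contributes only $O(r^{-0.9})$. Fixing a suitable $\zeta$ outside it and suitable $d_j'$, we obtain $\zeta'$ with $r^{-0.45}\le|\zeta'|\la1/r$ and
\[
\iint\Big(\int e^{i\,d_1\cdots d_k\,\zeta'\cdot(A-A')}\,d(\pi')^k\Big)\,dm(A)\,dm(A')\ga1 .
\]
By Theorem~\ref{mult}, the inner integral has modulus at most $r^{c/10}$ when $|\zeta'\cdot(A-A')|\ge r^{-0.1}$. So for some $A'$ the strip $\{A:|\zeta'\cdot(A-A')|<r^{-0.1}\}$ has mass $\ga1$. Its half-width is at most $r^{0.35}$.
\end{proof}

\section{Rigidity of the planes}\label{sec:rigid}

\begin{proposition}\label{rigid}
Let $\alpha,\mu,\nu$ be as in a bad configuration, and let $\kappa>0$. Suppose $p,q$ are bounded functions of $G$ with
\begin{equation}\label{plany}
|u-p-qx_1|\le\delta^\kappa
\end{equation}
on a large event $E$. Then there are $c>0$ and bounded numbers $p_*,q_*$, depending only on $\delta$, such that $|p-p_*|+|q-q_*|\lesssim\delta^c$ on a large subevent.
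\end{proposition}

\begin{proof}
Decrease $\kappa$ so that $\kappa\le1/2$, and so that $\kappa<\lambda$ if $\lambda>0$. Put $\tilde\ell=(x_1,u,y)$.

\medskip\noindent\textbf{Step 0: the directions may be assumed to vary.}
Suppose $[\tilde\ell]_1$ determines $[q]_c$ for some $c\in(0,\kappa]$. By \eqref{plany} it also determines $[p]_c$, and Corollary~\ref{cor}(iii) finishes the proof. So assume
\begin{equation}\label{qvar}
h([q]_c\,|\,[\tilde\ell]_1)>0\quad\text{for all }c>0 .
\end{equation}
We will derive a contradiction.

Let $\phi=\theta-\arctan(\alpha q)$. We claim that also
\begin{equation}\label{phivar}
h([\phi]_c\,|\,[\tilde\ell]_1)>0\quad\text{for all }c>0 .
\end{equation}
Otherwise Corollary~\ref{cor}(iii) gives $\phi=\phi_*+O(\delta^c)$ on a large subevent, for a constant $\phi_*$ and some $c\in(0,\kappa]$. By \eqref{plany},
\[
|1+i\alpha q|\Im(e^{i\phi}y)=\Im\big((1-i\alpha q)(x-z)\big)=\alpha p-\Im\big((1-i\alpha q)z\big)+O(\delta^\kappa).
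\]
So $G$ determines $[\Im(e^{i\phi_*}y)]_c$. By Corollary~\ref{cor}(iii) again, $\nu$ gives mass $\ga1$ to a strip of width $O(\delta^c)$. But such a strip has mass $\la\delta^{c(t-1)}$, and $t>1$. This proves \eqref{phivar}.

\medskip\noindent\textbf{Step 1: regularity at good scales.}
Let $a\le\kappa$ be good. By \eqref{plany}, $(G,[\ell]_a)$ determines $[u]_a$. So by Corollary~\ref{cor}(ii),
\begin{equation}\label{equiv}
[\ell]_a\text{ and }[\tilde\ell]_a\text{ determine each other.}
\end{equation}
If $a+c\le\kappa$, then $(G,[x_1]_{a+c})$ determines $[\ell]_{a+c}$, by \eqref{plany} and $y=e^{-i\theta}(x-z)$. So Corollary~\ref{cor}(ii) also gives
\begin{equation}\label{spread}
h([x_1]_{a+c}\,|\,G,[\ell]_a)\ge\eta c .
\end{equation}

From now on fix a good $a\in(0,\kappa/2]$. Corollary~\ref{cor}(i) gives
\[
h(G|[\bg]_a)\le6-3a\le h(G|[\ell]_a,[\theta]_a),
\]
so $I([\tilde\ell]_a;G|[\bg]_a)=0$. Apply Lemma~\ref{two} to the point $(p,q)$, with $W=[\bg]_a$, $D=[(x_1,u)]_a$ and the line given by \eqref{plany}. Its angle hypothesis follows from \eqref{spread} at the good scale $0$. We conclude that
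\begin{equation}\label{lip0}
[\bg]_a\text{ determines }[q]_a .
\end{equation}

\medskip\noindent\textbf{Step 2: rescaling.}
Let $T=[\tilde\ell]_a$, a cube with side $\Delta\sim\delta^a$ and lowest corner $\tilde\ell^0$. Define
\begin{gather*}
(X_1,U,Y)=(\tilde\ell-\tilde\ell^0)/\Delta,\qquad \widetilde X=(X_1,U),\qquad X=X_1+i\alpha U,\\
Z=X-e^{i\theta}Y,\qquad P=U-qX_1,\qquad L_b=([\widetilde X]_b,[Y]_b),\qquad\Gamma_b=([\theta]_b,[Z]_b).
\end{gather*}
Since $\kappa\ge2a$, the pair $(T,G)$ determines $[Z]_a$ and $[P]_a$.

Call $b\in[0,a]$ \emph{admissible} if $a+b$ is good. For such $b$, \eqref{equiv} shows that $(T,L_b)$ and $[\ell]_{a+b}$ determine each other. Hence $h(G|T,L_b)=6-2a-2b$. For $b\le b'\le a$, counting cubes gives $h(G|T,[\theta]_a,[Z]_{b'})\le6-3a-2b'$. The chain rule now gives
\begin{equation}\label{flat}
h([Z]_{b'}\,|\,T,L_b,[\theta]_a)=2(b'-b)\qquad(b\text{ admissible},\ b\le b'\le a),
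\end{equation}
the upper bound being trivial. Similarly $h(G|T,\Gamma_b)\le6-2a-3b\le h(G|T,L_b,[\theta]_b)$, so $I(L_b;G|T,\Gamma_b)=0$. Apply Lemma~\ref{two} to the point $(P,q)$, with $W=(T,\Gamma_b)$ and $D=[\widetilde X]_b$, using \eqref{spread}. This gives
\begin{equation}\label{lip}
(T,\Gamma_b)\text{ determines }[(P,q)]_b\qquad(b\text{ admissible}).
\end{equation}

Fix an admissible $w\in(0,a/2]$, and then $v\in(0,w]$ with $w+v$ admissible. The variable $[q]_w$ is determined by $(T,\Gamma_w)$, and by \eqref{lip0} also by $(T,[\theta]_a)$. Therefore
\[
h([q]_w|T,[\theta]_w)=I([q]_w;[Z]_w|T,[\theta]_w)\le I([\theta]_a;[Z]_w|T,[\theta]_w)=0,
\]
where the last equality follows from \eqref{flat} with $b=0$. After refining, we thus have on $E$
\[
q=q^0+\psi+O(\delta^{2w}).
\]
Here $q^0$ is a bounded function of $(T,[\theta]_w)$, and $\psi=O(\delta^w)$ is a function of $(T,[\theta]_a)$. We set both equal to zero at values that do not occur on $E$.

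\medskip\noindent\textbf{Step 3: an additive relation.}
Write $\theta=\theta^0+\vartheta$, where $\theta^0$ is the left endpoint of $[\theta]_w$. Put $\omega=1+i\alpha q^0$, and define real numbers $X',U',Y',Y'',H$ by
\[
\bar\omega X=X'+i\alpha U',\qquad\bar\omega e^{i\theta^0}Y=Y'+iY'',\qquad H=X'-Y'.
\]
Thus $U'=U-q^0X_1$ and $X'=X_1+\alpha^2q^0U=|\omega|^2X_1+\alpha^2q^0U'$. The linear map $\widetilde X\mapsto(X',U')$ and its inverse are bounded. On $E$, with errors $O(\delta^{2w})$,
\begin{equation}\label{taylor}
\Re(\bar\omega Z)=H+\vartheta Y'',\qquad-\Im(\bar\omega Z)=Y''-\alpha U'+\vartheta Y',\qquad P=U'-\psi X_1 .
\end{equation}
Let
\[
\Sigma=(T,[\theta]_w,[U']_w,[Y'']_w,[H]_{w+v}).
\]
This is a function of $(\ell,[\theta]_w)$. Reading the three identities \eqref{taylor} in reverse order shows that it is also determined by $(T,G)$. So \eqref{spread} gives
\begin{equation}\label{ha}
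h([X_1]_c|\Sigma)\ge\eta c\qquad(0\le c\le v).
\end{equation}

We have $Y'=X'-H=|\omega|^2X_1+k+O(\delta^w)$, where $k$ is a bounded function of $\Sigma$. Put
\[
A=(Y''-\alpha U',\,U'),\qquad\Psi=(|\omega|^2\vartheta,\,-\psi).
\]
Then \eqref{taylor} yields
\[
A+X_1\Psi=(-\Im(\bar\omega Z)-k\vartheta,\ P)+O(\delta^{2w}).
\]
The pair $(\Sigma,[\theta]_a)$ fixes $\Re(\bar\omega Z)$ up to $O(\delta^{w+v})$ and $\Im(\bar\omega Z)$ up to $O(\delta^w)$. So $h(\Gamma_{w+v}|\Sigma,[\theta]_a)\le v$. By \eqref{lip},
\begin{equation}\label{hc}
h([A+X_1\Psi]_{w+v}\,|\,\Sigma,[\theta]_a)\le v .
\end{equation}
On the other hand, $(\Sigma,L_w,[\theta]_a,[A]_{w+v})$ determines $[Z]_{w+v}$ by \eqref{taylor}, and $h(\Sigma|T,L_w,[\theta]_a)\le v$. So \eqref{flat} with $b=w$ gives
\begin{equation}\label{hb}
h([A]_{w+v}\,|\,\Sigma,[X_1]_v)\ge h([A]_{w+v}\,|\,\Sigma,L_w,[\theta]_a)\ge2v-v=v .
\end{equation}

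\medskip\noindent\textbf{Step 4: a linear relation.}
We claim that, after refining $E$, the point $A$ lies within $\delta^{w+v/3}$ of a line which is a function of $(\Sigma,[X_1]_v)$.

For each value of $(\Sigma,[X_1]_v)$, let $N$ be the supremum over lines of the conditional probability that $E$ occurs and $A$ lies this close to the line. If $\EE N\ga1$, the claim holds. Otherwise $\EE N\le\delta^{2c}$ along a subsequence, for some $c>0$. By Markov's inequality we may then refine so that $N\le\delta^c$ on $E$.

Condition on a popular value of $\Sigma$. Then $\ell$ and $\theta$ are independent, and $\theta$ is uniform on an interval of length $\sim\delta^w$. The quantities $X_1,A$ depend only on $\ell$, while $\Psi$ is an injective function of $\theta$. Also $A=A^0+O(\delta^w)$ for a constant $A^0$. Let $\mathcal S$ be the set of $\ell$ given which $E$ has probability at least $\PP(E)/4$. Then $E\cap\{\ell\in\mathcal S\}$ has conditional probability at least $\PP(E)/4$.

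Let $\tau$ be the left endpoint of $[X_1]_v$, and let $\pi$ be its law, restricted to the values taken on $\mathcal S$. Let $m_\tau$ be the image under $\delta^{-w}(A-A^0)$ of the law of $\ell$ given $\tau$, restricted to $\mathcal S$. Let $\sigma$ be the law of $\delta^{-w}\Psi$. We check the hypotheses of Lemma~\ref{sp}. Hypothesis (a) follows from \eqref{ha} and \eqref{unif}. Hypothesis (b) follows from \eqref{hb} and \eqref{unif} for $m_\tau$, and from the uniform distribution of $\vartheta$ for $\sigma$. Hypothesis (c) follows from \eqref{hc} and (E3).

So some $m_\tau$ gives mass $\ga1$ to the $\delta^{v/3}$-neighbourhood of a line. By the definition of $\mathcal S$, this gives $N\ga1$ at a value occurring on $E$. This contradiction proves the claim.

Consequently, on $E$,
\begin{equation}\label{linear}
n_1U'+n_2Y''=n_3+O(\delta^{w+v/3}),\qquad\max\{|n_1|,|n_2|\}=1,
\end{equation}
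where the $n_j$ are functions of $(\Sigma,[X_1]_v)$.

\medskip\noindent\textbf{Step 5: the contradiction.}
After pigeonholing, there is $c>0$ such that one of the following holds throughout $E$:
\[
\text{(I) }|n_1|,|n_2|\ga1;\qquad\text{(II) }|n_2|\le\delta^c;\qquad\text{(III) }|n_1|\le\delta^c .
\]
Choose $0<b\le\min\{c,v/3\}$ with $w+b$ admissible. Abbreviate $[\,\cdot\,]_{w+b}$ to $\langle\cdot\rangle$, and put
\[
\cB=(T,[\theta]_w,L_w),\qquad h_X=h(\langle\widetilde X\rangle|\cB),\qquad h_Y=h(\langle Y\rangle|\cB).
\]
Given $\cB$, the points $x$ and $y$ are independent. Since $a+w$ is good,
\begin{equation}\label{surplus}
h_X+h_Y=h([\ell]_{a+w+b}|[\ell]_{a+w})>2b,\qquad\text{whereas}\qquad h(\langle H\rangle|\cB)\le b .
\end{equation}

By \eqref{flat}, $h([Z]_{w+v}|T,L_{w+b},[\theta]_a)=2(v-b)$. The imaginary part of $\bar\omega Z$ accounts for at most $v-b$ of this. So \eqref{taylor} gives
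\[
h([H]_{w+v}|\cB,L_{w+b})\ge v-b\ge h([H]_{w+v}|\cB,\langle H\rangle).
\]
That is,
\begin{equation}\label{digits}
I(L_{w+b};[H]_{w+v}\,|\,\cB,\langle H\rangle)=0 .
\end{equation}
The coefficients in \eqref{linear} are determined by $(\cB,[H]_{w+v})$, and $\cB$ fixes $U',Y''$ up to $O(\delta^w)$. So, given $(\cB,[H]_{w+v})$:
\begin{itemize}
\item in case (I), $\langle U'\rangle$ and $\langle Y''\rangle$ determine each other;
\item in case (II), $\langle U'\rangle$ is determined;
\item in case (III), $\langle Y''\rangle$ is determined.
\end{itemize}
By \eqref{digits}, the same statements hold given only $(\cB,\langle H\rangle)$.

In case (I), $(\cB,\langle H\rangle,\langle Y\rangle)$ determines $\langle U'\rangle$ and $\langle X'\rangle$, hence $\langle\widetilde X\rangle$. By independence,
\[
h_X=h(\langle\widetilde X\rangle|\cB,\langle Y\rangle)\le h(\langle H\rangle|\cB)\le b .
\]
Likewise $h_Y\le b$. This contradicts \eqref{surplus}.

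In case (II), independence and $H=X'-Y'$ give
\[
b\ge h(\langle H\rangle|\cB)\ge h(\langle U'\rangle|\cB)+h(\langle H\rangle|\cB,\langle\widetilde X\rangle)=h(\langle U'\rangle|\cB)+h(\langle Y'\rangle|\cB).
\]
In case (III) we get in the same way $b\ge h(\langle Y''\rangle|\cB)+h(\langle X'\rangle|\cB)$. Both inequalities contradict \eqref{surplus} once we know that
\begin{equation}\label{half}
h(\langle U'\rangle|\cB),\ h(\langle X'\rangle|\cB)\ge h_X/2,\qquad h(\langle Y'\rangle|\cB),\ h(\langle Y''\rangle|\cB)\ge h_Y/2 .
\end{equation}

For $U'=U-q^0X_1$, apply Lemma~\ref{two} to the point $\widetilde X$, with $W=(T,L_w)$ and $D=([\theta]_w,\langle U'\rangle)$. The line has slope $q^0=q+O(\delta^w)$, so \eqref{qvar} gives the angle hypothesis. Since $\theta$ is independent of $\ell$, we obtain
\[
h_X\le2I(\langle\widetilde X\rangle;[\theta]_w,\langle U'\rangle\,|\,T,L_w)\le2h(\langle U'\rangle|\cB).
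\]
The same argument applies to $Y'$ and $Y''$ by \eqref{phivar}, because $\arg(\bar\omega e^{i\theta^0})=\phi+O(\delta^w)$. It applies to $X'=X_1+\alpha^2q^0U$ when $\lambda=0$, because then $\alpha\ga1$.

Finally let $\lambda>0$, so that $\alpha\le\delta^\kappa$. Then $(\cB,\langle X'\rangle,\langle Y\rangle)$ determines $[\ell]_{a+w+b}$, and hence $\langle\widetilde X\rangle$ by \eqref{equiv}. By independence $h(\langle X'\rangle|\cB)=h_X$. This proves \eqref{half} and the proposition.
\end{proof}

\section{The bootstrap}\label{sec:boot}

\begin{proposition}\label{nobad}
There is no bad configuration.
\end{proposition}

\begin{proof}
The set of exponents of bad configurations is closed in $[0,1/2]$. Indeed, if $\lambda_j\to\lambda$, take from the $j$th configuration one term in which $\delta$ and all the $o(1)$ exponents are at most $1/j$ in modulus. So if a bad configuration exists, there is one with the largest possible exponent $\lambda$.

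\medskip\noindent\textbf{Case $\lambda<1/2$.}
Let $\kappa$ be as in Lemma~\ref{planes}. That lemma and Proposition~\ref{rigid} give $c\in(0,\kappa/2]$, bounded numbers $p_*,q_*$, and a large event on which $|\cX f|\ga1$ and
\begin{equation}\label{strip}
|u-p_*-q_*x_1|\le\delta^{2c}.
\end{equation}
Replace $\mu$ by its normalised restriction to the strip \eqref{strip}. We still have a bad configuration.

Put $\phi_*=\arctan(\alpha q_*)$ and $\alpha'=\alpha\delta^c$. Split $f=f'+f''$ with a smooth Fourier multiplier in $z$, so that $|\arg\xi-\phi_*|\le\alpha'$ on the spectrum of $f'$, and $|\arg\xi-\phi_*|\ge\alpha'/2$ on that of $f''$. The multiplier can be taken to be a bump adapted to a $\delta^{-1}\times\alpha'\delta^{-1}$ rectangle, so $f'$ and $f''$ are bounded. Along a subsequence, one of $\EE|\cX f'|$ and $\EE|\cX f''|$ is $\ga1$.

Suppose it is the second. Lemma~\ref{planes}, applied to a constant multiple of $f''$, gives functions $p,q$ of $G$ and a large event on which
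\[
|u-p-qx_1|\le\delta^{2c},\qquad|q-q_*|\ge\delta^c/3 .
\]
Together with \eqref{strip}, this shows that $G$ determines $[x]_c$, and hence $[\ell]_c$. This contradicts Corollary~\ref{cor}(ii) with $a=0$.

So $\EE|\cX f'|\ga1$. Apply the maps $x\mapsto e^{-i\phi_*}(x-i\alpha p_*)$ and $y\mapsto e^{-i\phi_*}y$, and the corresponding rigid motion of $z$. Now $\mu$ lives in a bounded part of $\{|\Im x|\le\alpha'\}$, and $f'$ has Fourier support in $\Xi_{\alpha'}$. Cut $\mu$ into $O(1)$ pieces, keep a suitable one, translate it horizontally, and normalise $\mu$ and $f'$. The result is a bad configuration of exponent $\lambda+c\le1/2$. This contradicts maximality.

\medskip\noindent\textbf{Case $\lambda=1/2$.}
Enlarging $\alpha$, assume $\alpha\ge\delta^{1/2}$. Write $F=\cX f=\sum_JF_J$ by splitting the $\theta$-integral into $O(1/\alpha)$ intervals $J$ of length $\sim\alpha$. Then $|F_J|\lesssim\alpha$.

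Fix $x_2=\Im x$. As a function of $(x_1,y)\in\R^3$, $F_J$ has frequencies $(\xi_1,-e^{-i\theta}\xi)$ with $\xi\in\Xi_\alpha$ and $\theta\in J$. These lie within $O(\alpha^2/\delta)$ of the light cone, over a sector of angle $O(\alpha)$. Since $\alpha^2/\delta\ge1$, this remains true after multiplication by a Schwartz function with Fourier support in the unit ball. So Theorem~\ref{dec}, rescaled, gives
\[
\int_Q|F|^6\,dx_1\,dy\la(\alpha^{-1}\alpha^2)^3=\alpha^3
\]
for every $x_2\in\R$ and every unit cube $Q\subset\R^3$.

As a function on $\R^4$, $F$ has frequencies $O(\alpha/\delta)$ in $x_2$ and $O(1/\delta)$ in the other variables. Cover $[-1,1]\times[-\alpha,\alpha]\times[-1,1]^2$ by a grid of boxes $\Pi$ of dimensions $\delta\times(\delta/\alpha)\times\delta\times\delta$. The reproducing formula bounds $\sup_\Pi|F|^6$ by an average of $|F|^6$ against a rapidly decaying weight adapted to $\Pi$. Since $\delta/\alpha\le\alpha$, summing gives
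\[
\sum_\Pi|\Pi|\sup_\Pi|F|^6\la\alpha\cdot\alpha^3 .
\]
Also $|\Pi|=\delta^4/\alpha$ and $(\mu\times\nu)(\Pi)\la(\delta/\alpha)^s\delta^t$. Hence
\[
\EE|F|^6\la\alpha^{5-s}\delta^{s+t-4}=\delta^{\eta+(t-1)/2+o(1)} .
\]
This contradicts $\EE|F|\ga1$.
\end{proof}

\section{Proofs of the theorems}\label{sec:final}

Now let $\mu,\nu$ be probability measures on the unit disc. Put $m=\mu\times\nu$, $m_\theta=S_{\theta\#}m$ and $M=c_s(\mu)c_t(\nu)<\infty$. Note that $c_s(\mu),c_t(\nu)\ge1$. Let $P_\delta$ be a standard radial Littlewood--Paley projection to $\frac12\le\delta|\xi|\le2$.

\begin{proposition}\label{decay}
There is $\varepsilon=\varepsilon(s,t)\in(0,1)$ such that
\[
\int_0^{2\pi}\|P_\delta m_\theta\|_{L^1}\,d\theta\lesssim M\delta^\varepsilon\qquad(0<\delta\le1).
\]
\end{proposition}

\begin{proof}
The left side is always $O(1)$. So if the claim fails for every $\varepsilon$, there is a sequence with $\delta\to0$ and $M\la1$ along which the left side is $\ga1$.

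Split $[0,2\pi]$ into $O(1)$ intervals of length at most $1$. Split the multiplier smoothly into $O(1)$ sectors of half-angle $1/10$, and split $\mu$ into $O(1)$ pieces of diameter at most $1/10$. One choice of pieces still contributes $\ga1$, so its piece of $\mu$ has mass $\ga1$; normalise that piece. By $L^1$--$L^\infty$ duality, there is a bounded $f$ with $\EE|\cX f|\ga1$ whose Fourier support in $z$ lies in a sector of half-angle $1/10$. Rotate $\nu$ to move the interval into $[0,1]$, rotate the plane to centre the sector, and translate $\mu$. This gives a bad configuration with $\alpha=1/10$ and $\lambda=0$, contrary to Proposition~\ref{nobad}.
\end{proof}

Sum over dyadic $\delta$. We find that $m_\theta$ has a density $\rho_\theta$ for almost every $\theta$, jointly measurable in $(\theta,z)$. By Bernstein's inequality, translation by $z$ changes $P_\delta m_\theta$ in $L^1$ by $\lesssim\min\{1,|z|/\delta\}\|P_\delta m_\theta\|_1$. Hence
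\begin{equation}\label{holder}
\int_0^{2\pi}\|\rho_\theta(\cdot+z)-\rho_\theta\|_1\,d\theta\lesssim M|z|^\varepsilon .
\end{equation}

\begin{lemma}\label{tail}
For every $\beta>0$ there are $c,r_0>0$, depending only on $s,t,\beta$, such that if $r\le r_0$ and $M\le r^{-5}$, then
\[
\int_0^{2\pi}m_\theta\{\rho_\theta>Mr^{-\beta}\}\,d\theta\le r^c .
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $r\to0$ and left side $r^{o(1)}$. After rotating $\nu$, the same holds for the integral over $[0,1]$. Put $\delta=r^{6/\varepsilon}$, and let $\bar\rho_\theta$ be obtained by averaging $\rho_\theta$ over the squares of the $\delta$-grid. By \eqref{holder}, $\int\|\rho_\theta-\bar\rho_\theta\|_1\,d\theta\lesssim r$. So the set where $\rho_\theta>2\bar\rho_\theta$ has $dm_\theta\,d\theta$-measure $O(r)$. Therefore
\[
F=\{(\theta,z):0\le\theta\le1,\ \bar\rho_\theta(z)>Mr^{-\beta}/2\}
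\]
has $dm_\theta\,d\theta$-measure $\ga1$. Lemma~\ref{kak} with $\eta'=0$ gives $|F^\delta|\ga1/M$. But the slices of $F$ are unions of $\delta$-squares, so $|F^\delta|\lesssim|F|\le2r^\beta/M$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{measures}]
The first estimate is \eqref{holder}. Lemma~\ref{tail} with $\beta=1$ shows that $\iint\rho_\theta^{\varepsilon'}\,dm_\theta\,d\theta<\infty$ for $0<\varepsilon'<c$. After decreasing $\varepsilon$, this is the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sets}]
It suffices to treat rotations, since we may also apply the result to a reflected copy of $B$. In (b), choose $0<s<\dim A$ and $0<t<\dim B$ with $s+t>2$. Frostman's lemma gives probability measures $\mu,\nu$ with compact supports in $A,B$ and with $c_s(\mu),c_t(\nu)<\infty$. After a dilation they live on the unit disc. Constants may now depend on $\mu,\nu$.

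(a) We pass from projections to slices by rescaling, in the spirit of \cite{M21}. For a dyadic cube $Q\subset\R^4$ of small side $r$, let $\rho_{Q,\theta}$ be the density of $S_{\theta\#}(m|_Q)$. The cubes with $m(Q)<r^5$ have total mass $O(r)$. For any other cube, normalise $m|_Q$, translate it to the origin, and dilate by $(2r)^{-1}$. We get a product of probability measures on the unit disc whose constant $M$ is $O(r^{s+t}/m(Q))$, hence at most $r^{-5}$. Apply Lemma~\ref{tail} and scale back. This gives
\begin{equation}\label{local}
\rho_{Q,\theta}(S_\theta(\ell))\lesssim r^{s+t-2-\beta}
\end{equation}
for all $(\ell,\theta)\in Q\times[0,2\pi]$ outside a set of $m\times\mathcal L^1$-measure at most $r^cm(Q)$.

Sum over $Q$ and over dyadic $r$, and apply the Borel--Cantelli lemma for each $\beta=1/j$, $j\in\mathbb N$. For almost every $\theta$, for $m$-almost every $\ell$ and for every $j$, the bound \eqref{local} then holds for all sufficiently small dyadic cubes $Q\ni\ell$.

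Fix such a $\theta$ and disintegrate $m=\int m_{\theta,z}\,dm_\theta(z)$, where $m_{\theta,z}$ is a probability measure on $S_\theta^{-1}(z)\cap\operatorname{spt}m$. For $m_\theta$-almost every $z$, we have $m_{\theta,z}(Q)=\rho_{Q,\theta}(z)/\rho_\theta(z)$ for all dyadic $Q$. So for $m_\theta$-almost every $z$, the measure $m_{\theta,z}$ has lower dyadic local dimension at least $s+t-2$ almost everywhere. By the mass distribution principle, $S_\theta^{-1}(z)\cap(A\times B)$ has dimension at least $s+t-2$. The map $(x,y)\mapsto x$ is a similarity from this set onto $A\cap(e^{i\theta}B+z)$. Since $m_\theta$ is an absolutely continuous probability measure, these $z$ include a set of positive Lebesgue measure.

(b) The function $\theta\mapsto\|P_\delta m_\theta\|_1$ is $O(1/\delta)$-Lipschitz. By Proposition~\ref{decay}, the set where it exceeds $\delta^{\varepsilon/4}$ is therefore covered by $O(\delta^{-1+\varepsilon/2})$ intervals of length $\delta^{1+\varepsilon/4}$. The limit superior of these sets over dyadic $\delta$ has dimension at most $1-\varepsilon/2$. For every other $\theta$, the Littlewood--Paley series of $m_\theta$ converges in $L^1$. Then $m_\theta$ is absolutely continuous and supported in $A-e^{i\theta}B$, so this set has positive area.
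\end{proof}

\end{document}
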